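# Finitely Many Obstructions to Erdős–Pósa Dualities for Topological Minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal F$ be a finite set of graphs and let $\mathcal G$ be a class closed under topological minors. We determine exactly when the subdivisions of members of $\mathcal F$ have the Erdős–Pósa property in $\mathcal G$. Although topological minors are not well-quasi-ordered, the property fails if and only if $\mathcal G$ contains one of *finitely many* classes. Each of them consists of subcubic graphs on a surface, with copies of fixed graphs attached along the boundary, and the list is computable from $\mathcal F$. The theorem also holds for graphs with colored vertices, so it covers minors, rooted minors and colorful minors.

For minors, finiteness was proved by Paul, Protopapas, Thilikos, and Wiederrecht, who suspected that no comparable theory exists for topological minors. We also answer their question on constructivity, by giving an algorithm that decides from the two obstruction sets whether a target class and an environment class form an Erdős–Pósa pair. Finally, we disprove their conjecture that the number of minimal counterexamples is polynomial in the size of the obstructions.

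## 1 Introduction

An Erdős–Pósa duality says that if many vertices are needed to destroy all copies of a structure, then many disjoint copies are present. Whether this is true depends on the structure and on the graphs in which we look for it. In this paper we classify all such dualities for finite families of topological minors. The classification is finite and effective.

### 1.1 Erdős–Pósa dualities for topological minors

**Topological minors.** Graphs are finite and simple. Every vertex carries a set of colors from a fixed finite palette, which the reader may take to be empty. A *model* of $F$ in $G$ is a subgraph of $G$ that is a subdivision of $F$, where each branch vertex carries at least the colors of the vertex of $F$ that it represents. If $G$ has a model of $F$, then $F$ is a *topological minor* of $G$. A class is *closed* if it contains all topological minors of its members. We write $\mathsf{excl}(\mathcal Z)$ for the class of graphs with no model of a member of $\mathcal Z$.

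**Erdős–Pósa pairs.** Let $\mathcal F$ be a finite set of non-empty graphs. Let $\nu_{\mathcal F}(G)$ be the maximum number of disjoint models of members of $\mathcal F$ in $G$. Let $\tau_{\mathcal F}(G)$ be the minimum size of a vertex set meeting all such models. Following [14], we call $(\mathcal F,\mathcal G)$ an *EP-pair* if $\tau_{\mathcal F}$ is bounded on $\mathcal G$ by a function of $\nu_{\mathcal F}$. A closed class $\mathcal G$ for which this fails is a *counterexample* for $\mathcal F$.

Minors are a special case. A graph has a $Z$-minor if and only if it has a model of one of finitely many graphs obtained from $Z$ by splitting vertices. Rooted and colorful minors are captured in the same way, using colors.

**Earlier work.** Erdős and Pósa [3] proved the duality for cycles. Robertson and Seymour [16] showed that $Z$-minors satisfy it in the class of all graphs exactly when $Z$ is planar. For subdivisions it can fail even when the graph is a tree [24]. Liu [9] proved that it always holds if each vertex may be used twice. He also reports an unpublished characterization, with Postle and Wollan, of the graphs whose subdivisions satisfy the duality in the class of all graphs. The corresponding question for colorful minors was recently settled in [15].

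The closest result to ours is due to Paul, Protopapas, Thilikos, and Wiederrecht [14]. They proved that every minor-closed target class has only finitely many minimal minor-closed counterexamples. This agrees with the open conjecture that minor-closed classes are well-quasi-ordered by inclusion.

Topological minors offer no such reason for optimism. They are not well-quasi-ordered, so a counterexample need not obviously contain a minimal one. The authors of [14] asked how far their theory extends to topological minors, and suggested that such an extension is impossible or extremely complex. They also asked for a constructive algorithm that recognizes EP-pairs, already in the case of minors.

### 1.2 Our results

**Patterns.** A *flower* is a graph with a non-empty, linearly ordered set of *ports*. The ports are uncolored, pairwise non-adjacent vertices of degree one. A *pattern* $\pi$ consists of

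- a compact surface $\Sigma$, possibly empty or disconnected, each component of which has non-empty boundary,
- disjoint directed intervals $J_1,\dots,J_b\subseteq\partial\Sigma$, called *beds*,
- a flower $R_a$ for each bed $J_a$, and
- a possibly empty graph $R_0$.

A *$\pi$-graph* is built as follows. Draw an uncolored subcubic graph $D$ in $\Sigma$ without crossings. It may meet $\partial\Sigma$ only in vertices of degree at most one that lie in the interiors of beds. The vertices on $J_a$ must split into consecutive groups, each as large as the set of ports of $R_a$. Identify each group, in order, with the ports of a new copy of $R_a$. Finally, add any number of disjoint copies of $R_0$.

We denote by $\mathcal W(\pi)$ the class of topological minors of $\pi$-graphs. A pattern has *size at most $m$* if $\Sigma$ arises from at most $m$ discs by adding at most $m$ bands, and $R_0,\dots,R_b$ have at most $m$ vertices in total. Up to homeomorphism there are finitely many patterns of size at most $m$.

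**Entangled patterns.** Let $H$ be a connected subgraph of a $\pi$-graph that is not inside a copy of $R_0$. Its *trace* is the connected subset of $\Sigma$ consisting of $H\cap D$ and, for every flower copy that meets $H$, the shortest subinterval of the bed containing the ports of that copy.

A graph $F$ is *two-sided in $\pi$* if some $\pi$-graph has a model of $F$ with the following property. The traces of its components lie in pairwise disjoint discs, and each disc meets $\partial\Sigma$ in at most two intervals, each inside a bed. Components inside copies of $R_0$ are exempt from this condition. We call $\pi$ *entangled* for $\mathcal F$ if no member of $\mathcal F$ is two-sided in $\pi$.

**Theorem 1.1 (Main result).** *From every finite set $\mathcal F$ one can compute a finite set $\Pi(\mathcal F)$ of patterns such that the following hold for every closed class $\mathcal G$.*

1. *$\tau_{\mathcal F}$ is unbounded on $\mathcal G$ if and only if $\mathcal W(\pi)\subseteq\mathcal G$ for some $\pi\in\Pi(\mathcal F)$.*
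2. *$(\mathcal F,\mathcal G)$ is an EP-pair if and only if $\mathcal W(\pi)\not\subseteq\mathcal G$ for every entangled $\pi\in\Pi(\mathcal F)$.*

*In particular, every counterexample for $\mathcal F$ contains a minimal one, and there are finitely many minimal ones.*

Taking minor closures recovers the finiteness theorem of [14]. Taking $\mathcal G$ to be the class of all graphs shows that $\mathcal F$ has the Erdős–Pósa property exactly when no pattern in $\Pi(\mathcal F)$ is entangled.

**Theorem 1.2.** *There is an algorithm that, given finite sets of graphs $\mathcal F$ and $\mathcal Z$, decides whether $(\mathcal F,\mathsf{excl}(\mathcal Z))$ is an EP-pair. The same holds when the target and the environment are given by excluded minors.*

It was conjectured in [14] that the number of minimal counterexamples is polynomial in the maximum size $h$ of an obstruction. This is false.

**Theorem 1.3.** *For infinitely many $h$ there is a minor-closed class whose obstructions have $h$ vertices and which has $2^{\Omega(h^2)}$ minimal minor-closed counterexamples.*

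### 1.3 A short description of the proof

A family of subgraphs is *half-integral* if no vertex lies in more than two of them. By Liu's theorem, a graph with large $\tau_{\mathcal F}$ has a large half-integral family of models. Our main technical result turns such a family into a pattern whose size depends only on the graph being packed.

**Theorem 1.4 (Pattern theorem).** *For every non-empty graph $F$ one can compute an integer $m(F)$ with the following property. For every $k$ there is an $N$ such that, if $G$ has a half-integral family of $N$ models of $F$, then there is a pattern $\pi$ of size at most $m(F)$ with $F\in\mathcal W(\pi)$ such that every $\pi$-graph on at most $k$ vertices is a topological minor of $G$.*

Models that cannot be made disjoint define a tangle. If this tangle controls a large clique minor, we reroute the models disjointly. Otherwise the graph is nearly embedded in a surface. We then cut each model into pieces near its branch vertices and near the vortices, and regard the rest of the model as curves. Two lemmas carry the argument.

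- The *pruning lemma* (Section 3) shows that boundedly many pieces of each model suffice.
- The *grafting lemma* (Section 4) shows that disjoint pieces can be reconnected by any subcubic graph drawn in the surface. It needs no connectivity assumption on the ends of the pieces.

Since the family is half-integral, the pruned pieces of many models are disjoint and do not interleave. They become the flowers (Section 5).

Several ideas come from elsewhere. Flowers, and their arrangement along a boundary, are from [14], where the unique linkage theorem is used to bound how often a model enters a vortex. The grafting lemma is a relative of the combing lemma of [5]. The division into a clique case and a surface case, and the enlargement of vortices by zones, follow Liu [9], Liu and Thomas [10], and Dvořák [2]. We do not use the theorems of [14].

## 2 Preliminaries

### 2.1 Packings, linkages, and separators

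**Proposition 2.1** (Liu [9]). *For every graph $F$ there is a function $f$ such that, for all $k$, every graph has either a half-integral family of $k$ models of $F$ or a set of at most $f(k)$ vertices meeting all models of $F$.*

Liu's theorem lets each branch vertex be restricted to a prescribed set, which gives the colored version.

A *linkage* is a set of disjoint paths. The next statement follows by iterating [5, Lemma 1], a consequence of the unique linkage theorem [23, 7].

**Proposition 2.2.** *There is a computable non-decreasing function $\ell$ with the following property. Let $L$ be a linkage of at most $n$ paths in a graph, and let $B$ be a subgraph of maximum degree at most two. Then there is a linkage $L^*\subseteq L\cup B$ joining the same pairs of vertices as $L$ such that $\mathsf{tw}(L^*\cup B)\le\ell(n)$.*

We combine this with the usual bramble bound:

$$\text{if each of $m$ disjoint paths meets each of $m$ disjoint cycles, then the treewidth is at least } m-1. \tag{1}$$

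**Proposition 2.3** ([20, (5.3)]). *Let $S\subseteq V(G)$, and let $G$ have a clique minor with at least $3|S|/2$ branch sets. Suppose that no separation $(X,Y)$ of order less than $|S|$ has $S\subseteq V(X)$ and a branch set inside $Y-V(X)$. Then for every partition of $S$ there are disjoint connected subgraphs whose intersections with $S$ are the parts.*

The following is the standard bound on important separators [12, 1].

**Proposition 2.4.** *Let $v\in V(G)$, $Y\subseteq V(G)$ and $p\ge0$. Consider the connected sets $U\ni v$ such that $|N(U)|\le p$ and $U\cup N(U)$ avoids $Y$. At most $4^p$ of them are maximal under inclusion.*

### 2.2 Tangles on surfaces

If $(A,B)$ belongs to a tangle, we call $A$ a *small side* of order $|V(A\cap B)|$. A vertex set $S$ is *free* if no small side of order less than $|S|$ contains $S$. A tangle *controls* a $K_q$-minor if no small side of order less than $q$ contains a branch set.

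A tangle in a minor of $G$ induces a tangle in $G$. It is *conformal* with a tangle $\mathcal T$ of $G$ if the induced tangle is contained in $\mathcal T$. In that case, no small side of $\mathcal T$ whose order is less than that of the minor's tangle meets all branch sets of the minor.

Let $\Gamma$ be 2-cell embedded in a closed surface $\hat\Sigma$. Its *atoms* are its vertices, edges and faces. Its *radial graph* joins each face to the incident vertices. A tangle of order $\theta$ in $\Gamma$ is *respectful* if every cycle $\gamma$ of the radial graph of length less than $2\theta$ bounds a disc $\mathrm{ins}(\gamma)$ whose contents form a small side.

Such a tangle defines a metric $d$ on the atoms [18]. For $a\neq b$, the distance $d(a,b)$ is the least $t<\theta$ such that some closed radial walk of length at most $2t$ *encloses* both $a$ and $b$. This means that each of them lies on the walk, or in $\mathrm{ins}(\gamma)$ for a cycle $\gamma$ of the walk. If there is no such $t$, the distance is $\theta$.

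A *$t$-zone* around a vertex or face $x$ is an open disc that contains $x$, is bounded by a cycle of $\Gamma$, and whose closure contains only atoms at distance at most $t$ from $x$. We use the following facts. Facts (T1), (T2) and (T5) are also collected in [2].

- **(T1)** [21, (9.2)] If $2\le t\le\theta-3$, there is a $(t+2)$-zone around $x$ containing all atoms at distance less than $t$ from $x$.
- **(T2)** [19, (7.10)] Let $\theta\ge4t+3$. Deleting everything inside a $t$-zone leaves a 2-cell drawing with a conformal respectful tangle of order $\theta-4t-2$. Distances do not increase, and they drop by at most $4t+2$.
- **(T3)** [21, §4] If $\Gamma$ is a subdrawing of a 2-cell drawing $\Gamma^+$, the induced tangle of $\Gamma^+$ is respectful and has the same order. Two atoms of $\Gamma^+$ are at least as far apart as the atoms of $\Gamma$ containing them.
- **(T4)** Let $(A,B)$ belong to the tangle and have order $p$. Any two vertices of a connected subgraph $U$ of $A-V(B)$ are at distance at most $p$.
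- **(T5)** [19, (3.2)] For all $\hat\Sigma$ and $n$, the following holds when $\theta$ is large enough. Let $\Delta_1,\Delta_2,\dots$ be at most $n$ disjoint closed discs. Suppose that $\Delta_i$ meets $\Gamma$ exactly in a free set $S_i\subseteq\partial\Delta_i$ of at most $n$ vertices, and that the faces containing the interiors of the discs are pairwise at distance at least $\theta$. Let $M$ be a forest drawn in $\hat\Sigma$ that meets the discs exactly in $S=\bigcup S_i$. Then $\Gamma$ contains a forest whose components induce the same partition of $S$ as those of $M$.

To see (T4), note that the radial edges at $V(A\cap B)$ separate $U$ from the component of $\Gamma-V(A\cap B)$ to which the tangle points. By parity, a single cycle $\gamma$ among these edges does so. Then $U\subseteq\mathrm{ins}(\gamma)$.

### 2.3 Near-embeddings

The *depth* of a graph with a cyclically ordered set of boundary vertices is the maximum number of disjoint paths between two complementary intervals of that set. By [17, (8.1)], a graph of depth at most $\rho$ with boundary $v_1,\dots,v_n$ has a path decomposition $X_1,\dots,X_n$ with $v_i\in X_i$ and $|X_i\cap X_{i+1}|\le\rho$.

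We use the structure theorem of Robertson and Seymour [22] in the form given in [2] and [10].

**Proposition 2.5.** *For every $q$ there is a $\kappa$ such that, for every non-decreasing function $\varphi$, there are $\theta,\xi,\rho_0$ with the following property. Let $\mathcal T$ be a tangle of order at least $\theta$ in $G$ that controls no $K_q$-minor. Then there are a set $Z$ of at most $\xi$ vertices, a number $\rho\le\rho_0$, and a closed surface $\hat\Sigma$ in which $K_q$ does not embed, such that $G-Z$ is a union of edge-disjoint subgraphs placed in internally disjoint discs of $\hat\Sigma$. These subgraphs meet only in vertices on the boundaries of their discs. Moreover:*

1. *At most $\kappa$ of the subgraphs are* vortices, *and these have depth at most $\rho$. The others are* cells *and have at most three boundary vertices.*
2. *In a cell, each boundary vertex is joined to the other boundary vertices by paths that share only that vertex.*
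3. *The* skeleton $\Gamma$, *obtained by replacing every cell by a clique on its boundary vertices and omitting the vortices, is a 2-cell embedded minor of $G-Z$.*
4. *$\Gamma$ has a respectful tangle of order at least $\varphi(\rho)$ that is conformal with $\mathcal T-Z$. The faces holding distinct vortices are at distance at least $\varphi(\rho)$.*

In this setting, let $x$ be a vertex or face of $\Gamma$ and let $r\ge1$. The *$r$-core* of $x$ consists of all cells with a boundary vertex at distance at most $r$ from $x$, together with the vortex held by $x$, if there is one.

Let $\Lambda$ be a zone around $x$ that contains all atoms within distance $r+4$ of $x$ and no vortex face other than $x$. A *plot* $\Delta_x$ is a closed disc obtained by slightly enlarging $\overline\Lambda$. We subdivide the edges of $\Gamma$ where they cross $\partial\Delta_x$. The *local graph* $G_x$ is the part of $\Gamma$ in $\Delta_x$, with the members of the core put back in place of their cliques. Its vertices on $\partial\Delta_x$ have degree one and will serve as ports.

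## 3 Preliminary results

### 3.1 Pruning a sketch

A *sketch* of $F$ in a compact surface $\Sigma$ consists of a graph $R$ and a set of disjoint arcs in $\Sigma$, subject to two conditions.

- Some degree-one vertices of $R$, its *ports*, are placed at distinct points of $\partial\Sigma$, and the arcs join them in pairs.
- $R$ together with the arcs is a model of $F$ whose branch vertices are non-port vertices of $R$.

The graph $R$ itself is not drawn. Its components are the *pieces* of the sketch. A piece without branch vertices is a path between two ports.

Put $e=\max\{1,|E(F)|\}$ and $Q(F)=6(\ell(e)+1)^2e^{\ell(e)+1}$.

**Lemma 3.1 (Pruning).** *Let $\Sigma$ have $c$ boundary components. For every sketch of $F$ in $\Sigma$ there is a sketch of $F$ that uses a subset of its pieces, with their ports in the same positions, and has at most $c\,Q(F)$ ports.*

*Proof.* Among the sketches using a subset of the pieces, call one *minimum* if it has the fewest ports.

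In a minimum sketch, each region of $\Sigma$ cut along the arcs is incident with at most $e$ arcs. Otherwise two arcs on one region belong to the same subdivided edge of $F$. We could then join them through the region and discard the part of the subdivided edge between them, which contains a piece.

Take a minimum sketch and write $\ell=\ell(e)$. In a collar of each boundary component draw $\ell+2$ concentric circles, numbered starting from the boundary. Move the arcs so that each meets the collars in two radial segments, one at each end.

Apply Proposition 2.2 with $B$ the union of the circles and $L$ the interiors of the subdivided edges of $F$. The linkage $L^*$ yields a sketch that uses a subset of the pieces, so it is again minimum.

Fix a boundary component. Call an arc of the new sketch *low* if it lies in the collar of this component and avoids its last circle. Every other arc with an end on this component contains a path meeting all $\ell+2$ circles. By (1), there are at most $\ell+1$ such arcs. Their ends divide the boundary component into at most $2\ell+2$ intervals.

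Each low arc cuts a disc off the collar. Order the low arcs by inclusion of these discs. If a low arc meets circle $j$, then any low arc enclosing it must cross a radial segment beyond circle $j$, and so meets circle $j+1$. Hence every chain has at most $\ell+1$ members.

The arcs immediately below a given low arc are incident with a common region. So are the maximal low arcs within one of the $2\ell+2$ intervals. Each such set therefore has at most $e$ members. There are thus at most $(2\ell+2)(\ell+1)e^{\ell+1}$ low arcs, and at most $Q(F)$ ports on this boundary component. ∎

### 3.2 Subdivisions in a surface

**Lemma 3.2.** *For all $\hat\Sigma$ and $n$, the following holds when $\theta$ is large enough. Let $\Gamma$, the discs $\Delta_i$ and the set $S$ be as in (T5). Let $D$ be a subcubic graph on at most $n$ vertices, drawn in $\hat\Sigma$, that meets the discs only in vertices of $S$ of degree at most one in $D$. Then $\Gamma$ contains a subdivision of $D$ in which the vertices of $S\cap V(D)$ represent themselves and which avoids the rest of $S$.*

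*Proof.* We may assume that all isolated vertices of $D$ lie in $S$, by adding pendant edges.

The tangle points to a block of $\Gamma$. The two ends of any edge of this block form a free set. By (T4), every vertex is within distance $3$ of the block. By (T1), there are vertices at every prescribed distance from a fixed vertex, up to an error of $2$. So we can choose in this block one edge $e'$ for each edge $e$ of $D$, with all chosen edges far from each other and from the discs. Beside each $e'$ place a new disc meeting $\Gamma$ exactly in the ends of $e'$.

Subdivide each edge $e$ of $D$ twice and delete its middle edge. This leaves a forest. After a homeomorphism fixing the old discs, the two new leaves of $e$ are the ends of $e'$, and the forest otherwise avoids the new discs. Add the vertices of $S\setminus V(D)$ as isolated vertices and apply (T5).

Together with the edges $e'$, the resulting forest is a minor model of $D$. Since $D$ is subcubic and its vertices in $S$ have degree at most one, this model contains the required subdivision. ∎

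### 3.3 Zones of bounded depth

A lemma of the following kind appears in [10]. We include a proof.

**Lemma 3.3.** *In the setting of Proposition 2.5, let $t\ge r+5$, and let the tangle of $\Gamma$ have order large in terms of $t$. Let $x$ be a vertex or face such that no vortex face other than $x$ is within distance $5t+5$ of $x$. Then there is a $(5t+5)$-zone around $x$ that contains all atoms within distance $t$ of $x$, and whose local graph has depth at most $4t+\rho+5$ with respect to the boundary cycle of the zone.*

*Proof.* Among the radial cycles $\gamma$ of length at most $2t$ with $x\in\mathrm{ins}(\gamma)$, choose $\gamma_0$ with $\mathrm{ins}(\gamma_0)$ maximal. If there is none, let $\gamma_0=\mathrm{ins}(\gamma_0)=\{x\}$. Pick a point $x_0$ of $\gamma_0$. Let $K$ consist of the vertices within $4t$ radial steps of $x_0$, together with their incident edges and faces.

The set $K$ is open and connected, and its atoms are within distance $5t+2$ of $x$. By (T1), it lies in a $(5t+5)$-zone. The outer boundary of $\overline K$ in this zone is a cycle $C$, which bounds a zone $\Lambda\supseteq K$.

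Consider a closed radial walk of length at most $2t$ that encloses $x$. By the maximality of $\gamma_0$, it meets $\gamma_0$ or lies in $\mathrm{ins}(\gamma_0)$. In both cases everything it encloses lies in $\Lambda$. So $\Lambda$ contains all atoms within distance $t$ of $x$.

Every vertex of $C$ is incident with a face in $K$. Hence any two vertices of $C$ are joined through $K$ by a radial path with at most $4t+3$ vertices of $\Gamma$. A path of the local graph from one side of this radial path to the other either uses one of these vertices or crosses inside the vortex. The bound follows. ∎

### 3.4 Choosing centers

**Lemma 3.4.** *For every $h$ and every non-decreasing $\psi$ there is an $r^*$, and for every $N_1$ there is then an $N$, with the following property. In a metric space, let $V$ be a set of points pairwise at distance at least $\psi(r^*)$, and consider $N$ tuples of at most $h$ points. Then there are*

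- *a number $r$ with $1\le r\le r^*$,*
- *a set of* common centers, *consisting of $V$ and at most $h$ further points, and*
- *$N_1$ of the tuples, each with at most $h$* private centers,

*such that all these centers are pairwise at distance at least $\psi(r)$. Moreover, each point of a chosen tuple is within distance $r$ of a common center or of a private center of that tuple.*

*Proof.* Start with $r=1$, with $V$ as the common centers, and with each point of a tuple as one of its private centers. Call two points *near* if their distance is less than $\psi(r)$, and let $n$ be the current number of tuples. As long as possible, perform one of the following steps and then replace $r$ by $r+\psi(r)$.

1. If two common centers are near, delete one that is not in $V$.
2. If at least $n/2$ tuples have a private center near a common center or near another of their own private centers, keep only these tuples and delete that private center from each.
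3. If some point is near private centers of at least $\sqrt n$ tuples, keep only these tuples, delete one such private center from each, and make the point a common center.

Steps 2 and 3 occur at most $h$ times in total, and so step 1 occurs at most $h$ times. This bounds $r$ by some $r^*$, and the final $n$ is large if $N$ is large.

When no step applies, discard the fewer than $n/2$ tuples described in step 2. Each remaining tuple has private centers near those of fewer than $h\sqrt n$ others. Choose $N_1$ tuples greedily. ∎

## 4 Grafting

The ports of a piece need not form a free set, so Lemma 3.2 does not apply to them directly. We get around this by rerouting the pieces. Call a vertex *deep* if it lies in an $r$-core and every cell or vortex containing it belongs to that core.

**Lemma 4.1 (Grafting).** *For all $\hat\Sigma$, $k$ and $r$ there are $t\ge r+5$ and $\theta$ such that the following holds in the setting of Proposition 2.5, whenever the tangle of $\Gamma$ has order at least $\theta$.*

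*Take at most $k$ vertices or faces $x$, pairwise at distance at least $\theta$, with disjoint plots $\Delta_x$ whose zones contain all atoms within distance $t$ of $x$. Let $P$ be a subgraph of the union of the local graphs, and let $U$ be a set of at most $k$ deep vertices of $P$. Assume that $P$ is a subdivision of a graph $P_0$ with at most $k^2$ edges, whose vertices are the ports of $P$ and the members of $U$. Let $D$ be a subcubic graph on at most $k$ vertices, drawn in $\hat\Sigma$, that meets the plots exactly in the ports of $P$, each with degree at most one in $D$.*

*Then $G$ contains a subdivision of $P_0\cup D$ in which the vertices of $U$ represent themselves and every edge with an end in $D$ is subdivided.*

*Proof.* Put $\ell=\ell(k^2)$ and $s=(k+1)(\ell+2)$. Define
$$r_1=r+5,\qquad r_{j+1}=(4k+1)(r_j+3)+\ell+2,\qquad t=r_s+2.$$
Around each $x$, use (T1) with parameters $r_1,\dots,r_s$ to obtain nested zones bounded by disjoint cycles $C_1,\dots,C_s$. The vertices of $C_j$ are at distance between $r_j$ and $r_j+2$ from $x$. The core lies inside $C_1$, and the ports lie outside $C_s$.

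**Step 1: Rerouting.** Apply Proposition 2.2 to the linkage $L=P-U$, with $B$ the union of all these cycles. Let $L^*$ be the result and put $J=L^*\cup B$. The ends of the paths of $L$ are ports or lie in cores. Replacing $L$ by $L^*$ in $P$ gives another subdivision $P^*$ of $P_0$.

Let $f_x(j)$ be the maximum number of disjoint $C_1$–$C_j$ paths of $J$ in the annulus between these two cycles around $x$. This is non-increasing in $j$. By (1), it is at most $\ell+1$ for $j\ge\ell+2$. So the functions $f_x$ drop at most $k(\ell+1)$ times in total on $[\ell+2,s]$. Hence there is a $b\in[\ell+2,s-1]$ with $f_x(b)=f_x(b+1)$ for all $x$.

By Menger's theorem in the annulus, some closed curve $\gamma_x$ separating $C_1$ from $C_b$ meets $J$ exactly in a set $S_x$ of $f_x(b)$ vertices. Each of $f_x(b+1)$ disjoint $C_1$–$C_{b+1}$ paths meets $S_x$ exactly once. So there are disjoint paths, the *tails*, that start at the vertices of $S_x$, otherwise stay outside $\gamma_x$, and end on $C_{b+1}$.

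**Step 2: The sets $S_x$ are free.** Delete from $\Gamma$ everything inside the cycles $C_b$, and then put back the tails. Call the result $\Gamma^+$. The closed disc bounded by $\gamma_x$ meets $\Gamma^+$ exactly in $S_x$.

By (T2) and (T3), $\Gamma^+$ has a respectful tangle of large order, and distances have dropped by at most $k(4r_b+10)$. Each tail meets both $C_b$ and $C_{b+1}$. It therefore has two vertices whose distance in $\Gamma^+$ is at least
$$r_{b+1}-r_b-2-k(4r_b+10)>\ell+1.$$
Suppose that a small side of order less than $|S_x|\le\ell+1$ contains $S_x$. Some tail avoids the separator and so lies in this side, contradicting (T4). Thus $S_x$ is free. If $\theta$ is large, the faces containing the discs bounded by the curves $\gamma_x$ are also far apart.

**Step 3: Reconnecting.** Let $D'$ consist of $D$ and the parts of $P^*$ outside the curves $\gamma_x$. It is a subcubic graph drawn in $\hat\Sigma$. Where a path of $D'$ only touches some $\gamma_x$, push it off the curve. Now the vertices of $D'$ on the curves have degree at most one.

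Suppress the degree-two vertices of $D'$ that are not in $D$, and then subdivide every edge three times. The size of $D'$ is now bounded in terms of $k$. By Lemma 3.2, $\Gamma^+$ contains a subdivision of $D'$ rooted at the sets $S_x$. Together with the parts of $P^*$ inside the curves, it forms a subdivision of $P_0\cup D$.

This subdivision uses edges of the cores and clique edges of cells outside the cores. It does not use all three edges of the clique of such a cell, because each of its cycles contains a deep vertex or has length at least four. By item 2 of Proposition 2.5, we can replace the clique edges by paths in their cells. This gives the required subdivision in $G$. ∎

## 5 From a packing to a pattern

In this section we prove Theorem 1.4. Write $h=|V(F)|$ and $m(F)=3hQ(F)$.

Call a half-integral family of $N$ models *cohesive* if the following holds in their union $G$. For every set $X$ of $p<N/7$ vertices, some component of $G-X$ contains all but at most $2p+2$ of the models. We call this the *main* component.

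For large $N$, orienting each separation towards the main component defines a tangle $\mathcal T$ of order $\lfloor N/7\rfloor$ in $G$, since three small sides cannot meet all models. By construction,

$$\text{a small side of order $p$ meets at most $2p+2$ models.} \tag{2}$$

### 5.1 The clique case

**Lemma 5.1.** *For all $F$ and $k$ there is a $q$ such that the following holds for all large $N$. If the tangle of a cohesive family of $N$ models of $F$ controls a $K_q$-minor, then the union $G$ of the family has $k$ disjoint models of $F$.*

*Proof.* For the $i$th model $M_i$, let $S_i$ be the subgraph formed by its branch vertices and their incident edges. Put $p=k(h+2|E(F)|)$ and $q=3p$. The maximum degree of $G$ is at most $2h+2$. Put $p'=(2h+2)p$.

Call a connected vertex set $U$ *slim* if $|N(U)|\le p'$ and $U$ meets at most $2p'+2$ models. We claim that the slim sets containing a given vertex $v$ together meet at most $c=4^{p'}(2p'+2)$ models.

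Otherwise some $c+1$ slim sets containing $v$ together meet more than $c$ models. As $N$ is large, there are $2p'+3$ models avoiding these sets and their neighborhoods. Let $Y$ be their union. By Proposition 2.4, our slim sets lie in at most $4^{p'}$ connected sets $U^*$ that avoid $Y$ and have $|N(U^*)|\le p'$. No such $U^*$ is the main component of $G-N(U^*)$, so each meets at most $2p'+2$ models. This contradiction proves the claim.

By the claim, we can choose $k$ models, say $M_1,\dots,M_k$, such that no slim set meets two of $S_1,\dots,S_k$. Take $(A,B)\in\mathcal T$ of minimum order with $S_1\cup\dots\cup S_k\subseteq A$, and put $S=V(A\cap B)$. Then $|S|\le p$. By (2), the components of $A$ are slim. So the graphs $A_i$, where $A_i$ is the union of the components of $A$ that meet $S_i$, are pairwise disjoint.

At least $q-|S|$ branch sets of the clique minor lie in $B-S$. Proposition 2.3 applies to $S$ in $B$, because a separation violating its hypothesis would contradict the minimality of the order of $(A,B)$.

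Each maximal subpath of $M_i$ with no edge in $A_i$ has its ends in $S\cap V(A_i)$, and all these ends are distinct. Replace all these subpaths, for all $i\le k$, by disjoint paths in $B$ that meet $S$ only in their ends. This gives $k$ disjoint models. ∎

### 5.2 Laying out the beds

**Lemma 5.2.** *For all $F$, $k$ and $q$, the following holds for all large $N$. Suppose that the tangle of a cohesive family of $N$ models of $F$ controls no $K_q$-minor. Then there is a pattern $\pi$ with $F\in\mathcal W(\pi)$ such that every $\pi$-graph on at most $k$ vertices is a topological minor of the union $G$ of the family. The surface of $\pi$ is a disc with at most $Q(F)$ bands, and its graphs $R_0,\dots,R_b$ have at most $h+2Q(F)$ vertices in total.*

*Proof.* We first fix the constants. Take $\kappa$ from Proposition 2.5. For each $r$, let $t(r)$ and $\theta(r)$ satisfy Lemma 4.1 for $k$, $r$ and all of the finitely many surfaces in which $K_q$ does not embed. Choose a non-decreasing $\psi$ with $\psi(r)\ge\theta(r)+10t(r)+20$, and take $r^*$ from Lemma 3.4.

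Choose $\varphi$ so that $\varphi(\rho)$ is large compared with $\psi(r^*)$ and $\rho$, and apply Proposition 2.5. Finally, $N$ is large compared with everything so far. Below we pass several times to a large subfamily of the models.

**Step 1: Plots.** Keep only the models inside the main component of $G-Z$. By conformality, this component is not contained in a cell without boundary vertices.

Assign a point to each branch vertex. If the vertex lies in a vortex, use the face holding that vortex. Otherwise use the vertex itself if it belongs to $\Gamma$, and a boundary vertex of its cell if it does not.

Apply Lemma 3.4 to these tuples, with $V$ the set of vortex faces. We obtain $r$, at most $\kappa+h$ common centers, and a large subfamily in which each model has at most $h$ private centers. Every branch vertex of a model is deep in the $r$-core of a common center or of one of the model's private centers.

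Around each center take the zone of Lemma 3.3 with $t=t(r)$, and its plot. The plots are pairwise disjoint. Their local graphs have depth at most $\rho'=4t(r)+\rho+5$.

**Step 2: Sketches.** Let $M$ be one of the models. Its *own* plots are the common plots and its private ones. Wherever $M$ passes through a cell that is not in the core of one of its own plots, replace this subpath by the corresponding edge of $\Gamma$.

The result lies in the local graphs within the own plots of $M$, and is drawn without crossings outside them. So it is a sketch of $F$ in the surface $\Sigma_M$ obtained from $\hat\Sigma$ by removing the interiors of these plots.

By Lemma 3.1, we may prune this sketch to one with at most $(\kappa+2h)Q(F)$ ports. The number of pieces per model is now bounded independently of $N$. Every vertex of a piece, other than a port, is a vertex of the original model.

**Step 3: Separating the pieces.** Fix a common plot, and let $v_1,\dots,v_n$ be the boundary cycle of its zone. Take a path decomposition $X_1,\dots,X_n$ of its local graph with $v_i\in X_i$ and adhesion at most $\rho'$, disregarding the ports.

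There is a separation of $G-Z$ of order at most $2\rho'+1$ with $X_i$ on one side and all vertices of $\Gamma$ outside the open zone on the other. By (T2) and conformality, the second side is not small. So by (2), each bag meets at most $2(2\rho'+1+\xi)+2$ models.

The *span* of a piece in this plot is the interval of indices of the bags it meets. If two spans intersect, then one contains the left end of the other. Join two models if they have pieces with intersecting spans in some common plot. This graph has bounded average degree, so we can pass to a large independent set. Now pieces of different models are disjoint, and their ports do not interleave.

**Step 4: Flowers and beds.** In a common plot, group the pieces of a model that have ports according to the components of the intersection graph of their spans. Each group is a flower. The flowers of all models in this plot occupy disjoint intervals of its boundary. In a private plot, all pieces with ports form a single flower. The pieces without ports are components of the model, and we let $R_0$ be their union.

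Number the private plots of each model. Choose disjoint discs $O_1,O_2,\dots$ in $\hat\Sigma$ that avoid the common plots, such that $O_a$ contains the $a$th private plot of every model in its interior. Orient $O_a$, and use this orientation to order the ports of the private plots in it.

Suppress all degree-two vertices of the pieces other than branch vertices, keeping one on each path between two ports. Keep only the colors required by $F$. Finitely many possibilities remain. So we may assume that all models have the same $R_0$, the same sequence of flowers in each common plot, and the same flower in their $a$th private plot.

In a common plot, take the $k$ models whose first flowers come earliest, and let the first bed be an interval containing the ports of these $k$ flowers. Among the other models, take the $k$ whose second flowers come earliest, and use them to define the second bed. Continue in this way. The beds are disjoint and in the same order as the flowers of a single model. Each bed contains the ports of $k$ copies of its flower.

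For the $a$th private flower, let the bed be an interval of $\partial O_a$. The ports of $k$ copies of this flower can be joined to the bed, in order, by disjoint arcs in $O_a$.

Let $\Sigma_0$ be $\hat\Sigma$ with the interiors of the common plots and of the discs $O_a$ removed. For any one model $M$, shrinking each $O_a$ onto the $a$th private plot of $M$ gives a homeomorphism between $\Sigma_0$ and $\Sigma_M$. After sliding ports along the boundary, we obtain a sketch of $F$ in $\Sigma_0$ that uses $R_0$ and one copy of the flower of each bed.

**Step 5: Shrinking the pattern.** The surface $\Sigma_0$ may still depend on $k$. Write it as a disc with bands, with all beds on the boundary of the disc. Move the arcs so that they run through the bands in parallel strands. Regarding each strand as a piece, we have a sketch of $F$ in a disc. By Lemma 3.1, we can prune it to at most $Q(F)$ ports.

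Let $\Sigma\subseteq\Sigma_0$ consist of the disc and the bands still in use. Restrict each flower to its remaining pieces, and drop the beds whose flowers have vanished. This defines a pattern $\pi$ that satisfies the stated bounds, and the pruned sketch shows that $F\in\mathcal W(\pi)$.

**Step 6: Grafting.** Let $W$ be a $\pi$-graph on at most $k$ vertices. It uses at most $k$ copies of each flower and of $R_0$. By Steps 3 and 4, these copies are realized by pairwise disjoint pieces in at most $k$ plots, in the required order along each bed. Let $P$ be the union of these pieces, and let $U$ be the set of their branch vertices.

Slide the ports of the drawn part of $W$ along the beds, and extend them through the discs $O_a$, so that this drawn part is attached to the ports of $P$. Lemma 4.1 now gives a model of $W$ in $G$. ∎

### 5.3 Bringing everything together

*Proof of Theorem 1.4.* Let $F^1,\dots,F^c$ be the components of $F$, and let $M_i^a$ be the part of the $i$th model that represents $F^a$. By Ramsey's theorem, we may pass to a large subfamily in which, for each ordered pair $(a,b)$, either $M_i^a$ meets $M_j^b$ for all $i<j$, or it does so for no $i<j$. In the first case write $a\to b$. Here $a=b$ is allowed.

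Partition $\{1,\dots,c\}$ into the weak components $K$ of this relation. Let $F^K$ be the union of the $F^a$ with $a\in K$, and let $G^K$ be the union of the corresponding parts of all models. The graphs $G^K$ are pairwise disjoint.

If $K$ carries no arrow, then $G^K$ contains $k$ disjoint models of $F^K$.

Otherwise, we claim that the models of $F^K$ form a cohesive family. Delete $p$ vertices, and consider the indices of the models that are not hit. At most $2p$ indices are lost. Call an index *inner* if it is neither the first nor the last of those that remain.

If $a\to b$, then the first remaining $M_i^a$ meets all later $M_j^b$, and the last remaining $M_j^b$ meets all earlier $M_i^a$. So all $M_i^a$ and $M_i^b$ with $i$ inner lie in one component. Since $K$ is weakly connected, a single component contains all models with inner index. This proves the claim.

By Lemmas 5.1 and 5.2, every $K$ therefore yields either $k$ disjoint models of $F^K$ or a pattern as in Lemma 5.2. In the first case, use the pattern with empty surface and $R_0=F^K$.

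Let $\pi$ be the disjoint union of these patterns. Its size is at most $3hQ(F)$, and $F\in\mathcal W(\pi)$. A $\pi$-graph on at most $k$ vertices is a disjoint union of graphs that we have found in the disjoint subgraphs $G^K$. ∎

## 6 Packing and covering in a pattern

### 6.1 The covering number

**Lemma 6.1.** *If $F\in\mathcal W(\pi)$, then $\pi$-graphs contain arbitrarily large half-integral families of models of $F$.*

*Proof.* Let $W$ be a $\pi$-graph with a model of $F$. Take $k$ copies of its drawn part, and slide their ports so that different copies use disjoint stretches of each bed. Perturb the copies so that they meet only in finitely many transversal crossings of two edges.

Replace each crossing by a short edge shared by the two curves. The drawing becomes subcubic and free of crossings. Give each copy its own flowers and its own copies of $R_0$. The result is a $\pi$-graph containing a half-integral family of $k$ subdivisions of $W$. ∎

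### 6.2 The packing number

**Lemma 6.2.** *From $\pi$ and $F$ one can compute an integer $m$ such that the following are equivalent:*

1. *$F$ is two-sided in $\pi$;*
2. *$k\cdot F\in\mathcal W(\pi)$ for all $k$;*
3. *$m\cdot F\in\mathcal W(\pi)$.*

*Proof.* Assume (1). Replace each of the discs by $k$ parallel thinner discs, each with its own copy of the drawing and of the flowers. This gives (2), and (2) implies (3). It remains to derive (1) from (3) for a suitable $m$.

Call a component of $F$ *easy* if, in some $\pi$-graph, it has a model that lies in a copy of $R_0$ or whose trace lies in a disc meeting $\partial\Sigma$ in at most one interval, contained in a bed. Such a disc can be shrunk and moved next to the end of the bed. So easy components can be added to any configuration, and we may ignore them.

Take $m$ disjoint models of $F$ in a $\pi$-graph. Say that two of their components *conflict* if they meet a common flower copy. The conflict graph is a minor of the graph obtained by turning every flower copy into a clique.

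That graph is drawn in $\Sigma$ apart from boundedly many vortices of bounded width. Its clique minors are therefore bounded by a computable function of $\pi$ [6], and hence so is the average degree of the conflict graph [11]. If $m$ is large, we can select many pairwise non-conflicting components that include many models of each non-easy component of $F$. Their traces are pairwise disjoint.

For a selected trace $X$, take a thin regular neighborhood. Add to it every complementary disc that meets $\partial\Sigma$ in at most one interval, contained in a bed. Call the result $U(X)$.

A trace inside one of the added discs would belong to an easy component, so the surfaces $U(X)$ are pairwise disjoint. For the same reason, $U(X)$ is not a disc meeting $\partial\Sigma$ in at most one interval. Nor is it an annulus avoiding $\partial\Sigma$, since the component would then be uncolored, subcubic and planar, and hence easy.

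Double $\Sigma$ along its beds. If $U(X)$ meets $\partial\Sigma$ in $n$ intervals, its double has Euler characteristic $2\chi(U(X))-n$, which is at most $0$. By construction, no boundary circle of this double bounds a disc on its other side.

By additivity of the Euler characteristic, the number of traces with $2\chi(U(X))-n<0$ is bounded in terms of $\pi$. So is the number for which $U(X)$ is a Möbius band. Every other $U(X)$ is a disc meeting $\partial\Sigma$ in exactly two intervals. For large $m$, each non-easy component of $F$ has such a disc, and (1) follows. All bounds used are computable. ∎

Since $\mathcal F$ is finite, it follows that

$$\nu_{\mathcal F}\text{ is bounded on }\mathcal W(\pi)\text{ if and only if $\pi$ is entangled for }\mathcal F. \tag{3}$$

**Lemma 6.3.** *Given $\pi$ and a graph $H$, one can decide whether $H\in\mathcal W(\pi)$.*

*Proof.* Take a model of $H$ in a $\pi$-graph. We may assume that no branch vertex is a port, by moving it slightly into $\Sigma$. Remove a small open disc around each branch vertex in the drawn part, and regard the star inside that disc as a piece. The model becomes a sketch in a surface with at most $|V(H)|$ additional boundary components.

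By Lemma 3.1, a computable number of ports suffices. So $H\in\mathcal W(\pi)$ if and only if $H$ is a topological minor of a $\pi$-graph with at most a computable number of vertices. These $\pi$-graphs can be listed, because it is decidable whether a given graph has a drawing in $\Sigma$ with prescribed vertices in prescribed order on the beds. ∎

### 6.3 Proofs of the main theorems

*Proof of Theorem 1.1.* Let $\Pi(\mathcal F)$ be the set of patterns $\pi$ of size at most $\max_{F\in\mathcal F}m(F)$ such that $\mathcal W(\pi)$ contains a member of $\mathcal F$. This set is finite, and it is computable by Lemma 6.3.

By Lemma 6.1, $\tau_{\mathcal F}$ is unbounded on $\mathcal W(\pi)$ for each $\pi\in\Pi(\mathcal F)$. Conversely, let $\tau_{\mathcal F}$ be unbounded on a closed class $\mathcal G$. By Proposition 2.1, some $F\in\mathcal F$ has arbitrarily large half-integral families of models in members of $\mathcal G$.

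By Theorem 1.4, for every $k$ there is a $\pi\in\Pi(\mathcal F)$ such that $\mathcal G$ contains all $\pi$-graphs on at most $k$ vertices. One pattern $\pi$ occurs for infinitely many $k$, and then $\mathcal W(\pi)\subseteq\mathcal G$. This proves the first statement.

If $\pi\in\Pi(\mathcal F)$ is entangled, then $\mathcal W(\pi)$ is a counterexample by (3), and so is every closed class containing it.

Conversely, let $\mathcal G$ be a counterexample. For some $c$, the parameter $\tau_{\mathcal F}$ is unbounded on the closed class $\{G\in\mathcal G:\nu_{\mathcal F}(G)\le c\}$. By the first statement, this class contains $\mathcal W(\pi)$ for some $\pi\in\Pi(\mathcal F)$. By (3), $\pi$ is entangled. ∎

*Proof of Theorem 1.2.* Compute $\Pi(\mathcal F)$, and use Lemmas 6.2 and 6.3 to select its entangled members. By Theorem 1.1, $(\mathcal F,\mathsf{excl}(\mathcal Z))$ is an EP-pair if and only if each of the selected classes $\mathcal W(\pi)$ contains a member of $\mathcal Z$. This is decidable by Lemma 6.3. Finite sets of excluded minors can first be converted into finite sets of excluded topological minors. ∎

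When $\mathcal F$ describes a set of excluded minors, $\nu_{\mathcal F}$ is minor-monotone. The minor closure of each entangled class $\mathcal W(\pi)$ with $\pi\in\Pi(\mathcal F)$ is then a counterexample, and every minor-closed counterexample contains one of these finitely many classes.

*Proof of Theorem 1.3.* Let $n$ be large. Let $\mathcal Y$ be a family of $2^{\Omega(n^2)}$ pairwise non-isomorphic Hamiltonian graphs with $n$ vertices and $\lfloor n^2/4\rfloor$ edges. No member of $\mathcal Y$ is projective-planar, and none is a minor of another. Let $P$ be the Möbius ladder on $2n$ vertices.

For $Y\in\mathcal Y$, obtain $Z_Y$ by joining $P$ and $Y$ by one edge. The graphs $Z_Y$ have $h=3n$ vertices and form a minor antichain. We take them as the obstructions of the target class.

Let $\pi_Y$ be the pattern on the Möbius band with one bed, whose flower is $Y$ with one pendant port at the end of the joining edge. Let $\mathcal G_Y$ be the minor closure of $\mathcal W(\pi_Y)$. Then $Z_Y\in\mathcal G_Y$, so the covering number is unbounded on $\mathcal G_Y$ by Lemma 6.1.

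Each block of a $\pi_Y$-graph is an edge, a copy of $Y$, or a block of the drawn part. As $P$ is 2-connected and larger than $Y$, every $P$-minor lies in the drawn part. The projective plane does not contain two disjoint non-planar graphs, so the packing number is at most one on $\mathcal G_Y$. Thus $\mathcal G_Y$ is a counterexample, and it contains a minimal minor-closed counterexample $\mathcal C_Y$.

The description of the blocks also shows that $Y$ is the only member of $\mathcal Y$ in $\mathcal G_Y$. Since $\mathcal C_Y$ must contain some obstruction, it contains $Y$ and no other member of $\mathcal Y$. The classes $\mathcal C_Y$ are therefore pairwise distinct. ∎

## 7 Consequences and open problems

**Finiteness without well-quasi-ordering.** Theorem 1.1 shows that the finiteness of the set of minimal counterexamples does not depend on the containment relation being a well-quasi-order. It comes from the bound of Lemma 3.1. Our results do not settle the conjecture that minor-closed classes are well-quasi-ordered by inclusion, which remains the main open question behind [14].

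**Bounds.** The size of our patterns is explicit in terms of the linkage function $\ell$. We use Liu's theorem as a black box and give no explicit gap functions. The examples of Theorem 1.3 have many obstructions. We do not know whether a single excluded minor can have superpolynomially many minimal counterexamples.

**Infinite obstruction sets.** A closed class need not have finitely many obstructions, and our proof requires $\mathcal F$ to be finite. It would be interesting to know which infinite families, beyond those equivalent to a finite one, have finitely many minimal counterexamples.
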